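\documentclass[reqno,10pt]{amsart}

\usepackage[top=3.5cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{d\Gamma}

\begin{document}

\title[Uniform-in-time convergence in Hartree dynamics]{The Hartree Approximation Holds Uniformly in Time\\ If and Only If the Hartree Solution Scatters}
\author{Claude}
\date{Autonomous unpublished manuscript}

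\begin{abstract}
We consider $N$ bosons in $\R^3$ in the mean-field regime, with factorized initial data of finite energy. The pair potential is short range, has arbitrary sign and size, and may have a Coulomb singularity. We prove that the Hartree approximation holds uniformly in time if and only if the Hartree solution scatters. If it scatters, the marginal densities converge at the optimal rate $1/N$ uniformly in time, and the wave function has a time-uniform expansion to all orders. For solutions that scatter in both time directions, the $N$-body scattering operator converges to the nonlinear one. If the solution does not scatter, the error reaches a fixed positive size for every $N$. For data of finite variance this happens by a time of order $\sqrt N$, and this time scale is attained by nondegenerate ground states.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

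\subsection{Setting and history of the problem}

The mean-field Hamiltonian of $N$ bosons with a real, even pair potential $V$ is
\begin{equation}
H_N=-\sum_{j=1}^N\Delta_j+\frac1N\sum_{i<j}V(x_i-x_j),
\end{equation}
acting on the symmetric functions in $L^2(\R^{3N})$. Fix $\varphi\in H^1(\R^3)$ with $\|\varphi\|_2=1$. Let $\psi_{N,t}=e^{-itH_N}\varphi^{\otimes N}$, and let $\gamma^{(k)}_{N,t}$ be the partial trace of $|\psi_{N,t}\rangle\langle\psi_{N,t}|$ over $N-k$ particles. For large $N$, these marginal densities are governed by the Hartree equation
\begin{equation}\label{Hartree}
i\partial_t\varphi_t=-\Delta\varphi_t+(V*|\varphi_t|^2)\varphi_t,\qquad \varphi_0=\varphi .
\end{equation}
We write
\begin{equation}
\delta_N^{(k)}(t):=\Tr\Big|\gamma^{(k)}_{N,t}-|\varphi_t\rangle\langle\varphi_t|^{\otimes k}\Big| .
\end{equation}

The classical field limit goes back to Hepp \cite{H} and to Ginibre and Velo \cite{GV1}. The convergence $\delta^{(k)}_N(t)\to0$ at fixed $t$ was proved by Spohn \cite{S} for bounded potentials and by Erd\H os and Yau \cite{EY} for the Coulomb potential. Rodnianski and Schlein \cite{RS} obtained the rate $N^{-1/2}$; see also \cite{KP}. The bound
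\begin{equation}\label{known}
\delta_N^{(1)}(t)\le \frac{Ce^{Kt}}{N},
\end{equation}
which is optimal in $N$, is due to Erd\H os and Schlein \cite{ES} for bounded $V$, and to Chen and Lee \cite{CL} for $V\in L^3+L^\infty$. It was later extended to the Coulomb potential \cite{CLS} and to $L^2+L^\infty$ \cite{CLL}. Norm approximations and higher order expansions on bounded time intervals are given in \cite{GV2,GMM,LNS,BPPS}.

The estimate \eqref{known} gives no information when $t\gg\log N$. Its exponential factor has been removed in several dispersive situations. J.~Lee \cite{Lee} and Dietze and Lee \cite{DL} treated small, localized data. Nam, Rademacher and Soffer \cite{NRS} proved a time-uniform Bogoliubov approximation for repulsive $V\in C_0^2$ and smooth, localized data. These results rest on pointwise decay of $\varphi_t$ which makes $\|\varphi_t\|_\infty$ integrable in time. For a stationary condensate on the torus, an error growing linearly in time was obtained in \cite{BBM}.

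In this paper we determine exactly for which finite energy data the factor $e^{Kt}$ can be removed, when the potential is short range. We assume throughout that $V$ is $C^1$ away from the origin and that, for some $\sigma\in(0,1]$,
\begin{equation}\label{assumption}
|V(x)|+|x|\,|\nabla V(x)|\le C\,w(x),\qquad w(x):=|x|^{-1}\langle x\rangle^{-2-\sigma}.
\end{equation}
Examples are the Yukawa potentials $ge^{-|x|}/|x|$ with $g\in\R$ and all real, even Schwartz functions. We say that $\varphi_t$ \emph{scatters} if $e^{-it\Delta}\varphi_t$ has a limit $\varphi_+$ in $L^2$ as $t\to+\infty$.

\subsection{Notations and tools to be used}

Constants may depend on $V$, on $\varphi$ and on fixed indices, but never on $N$ or $t$. We write $O(N^{-\infty})$ for a quantity which is $O(N^{-m})$ for every $m$, uniformly in $t$. We abbreviate $V_{ij}=V(x_i-x_j)$ and $w_{ij}=w(x_i-x_j)$. Note that $w\in L^p$ for $1\le p<3$, and that $V^2\le C(1-\Delta)$ by Hardy's inequality. Hence \eqref{Hartree} is globally well-posed in $H^1$, and $\sup_t\|\varphi_t\|_{H^1}<\infty$ by conservation of mass and energy.

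Let $\F$ be the symmetric Fock space over $L^2(\R^3)$, with vacuum $\Omega$, creation and annihilation operators $a_x^\dag,a_x$, and number operator $\N$. We denote by $\Psi^{(n)}$ the $n$-particle component of $\Psi\in\F$, and by $P_N$ the projection onto the $N$-particle sector. Put $H_0=\dG(-\Delta)$ and
\[
\h=H_0+\V,\qquad \V=\frac1{2N}\iint dxdy\,V(x-y)a_x^\dag a_y^\dag a_ya_x .
\]
With the Weyl operators $W(f)=\exp(a^\dag(f)-a(f))$, we have
\begin{equation}\label{coherent}
\psi_{N,t}=d_NP_N\Psi_t,\qquad \Psi_t:=e^{-it\h}W(\sqrt N\varphi)\Omega,\qquad d_N:=\frac{\sqrt{N!}}{N^{N/2}e^{-N/2}}\le CN^{1/4}.
\end{equation}

We recall the fluctuation dynamics of \cite{H,GV1,RS}. Define
\begin{align*}
G_2(t)&=H_0+\dG(V*|\varphi_t|^2)+\iint dxdy\,V(x-y)\varphi_t(x)\overline{\varphi_t}(y)a_x^\dag a_y\\
&\quad+\frac12\iint dxdy\,V(x-y)\big(\varphi_t(x)\varphi_t(y)a_x^\dag a_y^\dag+\mathrm{h.c.}\big),\\
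G_3(t)&=\iint dxdy\,V(x-y)\big(\varphi_t(y)a_x^\dag a_y^\dag a_x+\mathrm{h.c.}\big),\qquad G_4=N\V ,
\end{align*}
which do not depend on $N$, and let $G=G_2+N^{-1/2}G_3+N^{-1}G_4$. There is a real phase $\omega(t)$ with $\omega(0)=0$ such that $W_t:=e^{-i\omega(t)}W(\sqrt N\varphi_t)$ has the property
\begin{equation}\label{Hepp}
i\partial_t\Xi=\h\Xi+F\quad\Longrightarrow\quad i\partial_t(W_t^\dag\Xi)=G(t)W_t^\dag\Xi+W_t^\dag F .
\end{equation}
We use \eqref{Hepp} only for vectors $\Xi$ and $F$ with at most $2N$ particles, locally bounded in $H^1$ and in $L^2$ respectively. All evolution equations are understood in Duhamel form with respect to $e^{-itH_0}$. We denote by $\U_2(t;s)$ the unitary propagator of $G_2(t)$; see \cite{GV1,CL}.

The coefficients of our expansion are $\Phi_{-1}=0$, $\Phi_0(t)=\U_2(t;0)\Omega$, and, for $j\ge1$, the solutions of
\begin{equation}\label{Phi j}
i\partial_t\Phi_j=G_2\Phi_j+G_3\Phi_{j-1}+G_4\Phi_{j-2},\qquad \Phi_j(0)=0.
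\end{equation}
They do not depend on $N$. We also set
\[
\Phi^{[J]}=\sum_{j=0}^JN^{-j/2}\Phi_j,\qquad \Lambda_t=d_NP_NW_t,\qquad \N_+=\dG\big(1-|\varphi_t\rangle\langle\varphi_t|\big).
\]

\subsection{Main theorems}

\begin{thm}\label{main}
Assume \eqref{assumption}, and let $\varphi\in H^1(\R^3)$ with $\|\varphi\|_2=1$.
\begin{enumerate}
\item[(a)] If $\varphi_t$ scatters, then for every $k$ there is a constant $C_k$ such that
\begin{equation}\label{uniform}
\sup_{t\ge0}\delta^{(k)}_N(t)\le\frac{C_k}{N}\qquad\text{for all }N\ge k.
\end{equation}
\item[(b)] If $\varphi_t$ does not scatter, then there is $c_0>0$ such that $\limsup_{t\to\infty}\delta^{(1)}_N(t)\ge c_0$ for every $N$. If moreover $|x|\varphi\in L^2$, then there is $C_0$ such that
\begin{equation}\label{failure}
\sup_{0\le t\le C_0\sqrt N}\delta^{(1)}_N(t)\ge c_0\qquad\text{for every }N.
\end{equation}
\end{enumerate}
\end{thm}

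For data of finite variance, the lifetime of the Hartree approximation is therefore either infinite or $O(\sqrt N)$. Part (a) is a consequence of the following description of the wave function.

\begin{thm}\label{expansion}
Under the assumptions of Theorem \ref{main}(a), we have $\sup_{t\ge0}\|(\N+1)^m\Phi_j(t)\|<\infty$ for all $j$ and $m$. Moreover, for all $J,m\ge0$,
\begin{equation}\label{expansion bound}
\sup_{t\ge0}\Big\|(\N_++1)^m\big(\psi_{N,t}-\Lambda_t\Phi^{[J]}(t)\big)\Big\|\le C_{J,m}N^{-(J+1)/2}.
\end{equation}
\end{thm}

Since the bounds are uniform in time, they pass to the scattering operator. The wave operators $\Omega_N^\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH_N}e^{-itH_0}$ of the free channel exist by Cook's method. Let $S_N=(\Omega_N^+)^\dag\Omega_N^-$. This operator need not be unitary, because the particles may form bound clusters.

\begin{thm}\label{S matrix}
Assume in addition that $e^{-it\Delta}\varphi_t\to\varphi_\pm$ in $L^2$ as $t\to\pm\infty$. Then $\|S_N\varphi_-^{\otimes N}\|=1-O(N^{-\infty})$, and the $k$-particle marginal $\gamma^{(k)}_{N,\mathrm{out}}$ of $S_N\varphi_-^{\otimes N}$ satisfies
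\[
\Tr\Big|\gamma^{(k)}_{N,\mathrm{out}}-|\varphi_+\rangle\langle\varphi_+|^{\otimes k}\Big|\le\frac{C_k}N .
\]
\end{thm}

Our last result concerns the sharpness of \eqref{failure}. Let $\E(u)=\|\nabla u\|_2^2+\frac12\int(V*|u|^2)|u|^2$, and let $E_N$ be the bottom of the spectrum of $H_N$.

\begin{thm}\label{ground}
Assume \eqref{assumption}. Let $\varphi=Q\ge0$ minimize $\E$ on the unit sphere of $L^2$. Suppose that $\E(Q)<0$ and that $E_N\ge N\E(Q)-C$. Then \eqref{failure} holds, while $\sup_{0\le t\le T_N}\delta_N^{(1)}(t)\to0$ whenever $T_N=o(\sqrt N)$.
\end{thm}

\begin{remark}
If $V$ is radial and nonincreasing, every $H^1$ solution scatters \cite{GV3}. In this case \eqref{uniform} holds for all data of finite energy. For other potentials both alternatives of Theorem \ref{main} can occur. The constant in \eqref{uniform} depends on the solution, and not only on $\|\varphi\|_{H^1}$.
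\end{remark}

\begin{remark}
Brooks and Seiringer \cite{BS} proved $E_N=N\E(Q)+O(1)$ when $\E(Q)<0$ and the minimizer is unique and nondegenerate modulo phases and translations. Their coupling $1/(N-1)$ changes $E_N$ only by $O(1)$. For $V=-1/|x|$, uniqueness and nondegeneracy are proved in \cite{Lieb,Len}. By the implicit function theorem they persist for $-e^{-\varepsilon|x|}/|x|$ with small $\varepsilon>0$, since this potential differs from $-1/|x|$ by at most $\varepsilon$.
\end{remark}

\begin{remark}
We do not know whether \eqref{failure} holds without the condition $|x|\varphi\in L^2$. Long-range potentials are not covered by our results.
\end{remark}

\subsection{Outline of the idea}

Put $b(t)=\|\varphi_t\|_\infty$. A Gronwall estimate for the number of excitations requires $b\in L^1(0,\infty)$. This fails for general $H^1$ data, even for the free equation. Scattering gives only
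\begin{equation}\label{b}
b\in L^2(0,\infty);
\end{equation}
see Lemma \ref{criterion}. We therefore write each interaction term as a product of two factors which should be square integrable in time. Define operators from $\F$ to $L^2(\R^6;\F)$ by
\[
(\A\Phi)(x,y)=w(x-y)^{1/2}a_xa_y\Phi,\qquad (\B_t\Phi)(x,y)=w(x-y)^{1/2}\varphi_t(y)a_x\Phi .
\]
If $\nu$ denotes multiplication by the bounded function $(V/w)(x-y)$, then
\begin{equation}\label{factorization}
G_3=\A^\dag\nu\B_t+\B_t^\dag\nu\A,\qquad G_4=\tfrac12\A^\dag\nu\A,\qquad \|\B_t\Phi\|\le Cb(t)\|\N^{1/2}\Phi\|.
\end{equation}
The quantity $\|\A\Phi\|^2$ counts pairs of particles that are close to each other.

For the dynamics $\U_2$ we show that this quantity is integrable in time. This is a global version of the Strichartz estimates in Fock space used by Chen and Lee \cite{CL}. It produces approximate solutions of arbitrarily high order, with errors that are square integrable in time.

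To compare them with the true solution, we need a similar estimate for $\Psi_t$, and a constant polynomial in $N$ suffices. For attractive $V$ such an estimate cannot be expected, since $\Psi_t$ may have a small component in which a positive fraction of the particles stays bound forever. We remove this component with a second reference wave. This is a free Schwartz wave $\chi_t$ which approximates $\varphi_t$ at late times with a fixed, $N$-independent accuracy. We project onto the states in which at most $cN$ particles are outside $\chi_t$. The commutator with this projection is integrable in time, and on its range an interaction Morawetz estimate holds for either sign of $V$.

Several ingredients have earlier sources. The retarded smoothing estimate for disjoint pairs is due to Iorio and O'Carroll \cite{IO}. Pair excitation kernels were used in \cite{GMM,BOS}, and global space-time estimates for them appear in \cite{CGMZ}. The multiplier is that of Lavine \cite{La} and of \cite{CKSTT}, where the interaction is repulsive. The gain from $N^{-1/2}$ to $N^{-1}$ comes from parity, as in \cite{RS,CL}. Part (b) rests on the quantum spreading of the center of mass, which is familiar in the physics of solitons \cite{LH}.

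\subsection{Arrangement of the paper}

Let $X$ be the space of functions $\Phi:[0,\infty)\to\F$ such that, for all $m$,
\[
\sup_t\|(\N+1)^m\Phi(t)\|+\|(\N+1)^m\A\Phi\|_{L^2_t}<\infty .
\]
Let $Y$ be the space of sources $F=F_1+\A^\dag F_2$ such that, for all $m$,
\[
\|(\N+1)^mF_1\|_{L^1_t}+\|(\N+1)^mF_2\|_{L^2_t}<\infty .
\]
The two spaces are paired by $\langle F,\Phi\rangle=\langle F_1,\Phi\rangle+\langle F_2,\A\Phi\rangle$, which is integrable in time. The proof is divided as follows.

\begin{enumerate}
\item In Section 2 we treat the quadratic dynamics.

\begin{prop}\label{U2 prop}
Assume \eqref{b}. Let $F\in Y$ and $\Phi(0)\in\bigcap_mD(\N^m)$. Then the solution of $i\partial_t\Phi=G_2\Phi+F$ belongs to $X$. Each seminorm of $\Phi$ is bounded by a seminorm of the data, with a constant depending only on $V$ and $\|b\|_{L^2}$. There is a real function $\theta$, independent of the data, such that $e^{-i\theta(t)}e^{itH_0}\Phi(t)$ converges in $\F$ as $t\to\infty$.
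\end{prop}

\item In Section 3 we prove the a priori estimate for the full dynamics. For a normalized Schwartz function $\chi$ and $c>0$, put
\[
\chi_t=e^{it\Delta}\chi,\qquad \M_t=\dG\big(1-|\chi_t\rangle\langle\chi_t|\big),\qquad \Pi_t=\one(\N\le2N)\,\one(\M_t\le cN).
\]

\begin{prop}\label{Morawetz prop}
There is $c>0$, depending only on $V$, with the following property. For every $\chi$ there are $T_0$ and $C$ such that, for large $N$,
\[
\int_{T_0}^\infty dt\,\|\A\,\Pi_t\Psi_t\|^2\le CN^3 .
\]
\end{prop}

\item In Section 4 we combine the two estimates.

\begin{prop}\label{comparison prop}
If $\varphi_t$ scatters, then $\Phi_j\in X$ for all $j$, and for every $J\ge 0$,
\[
\sup_{t\ge0}\|\Psi_t-W_t\Phi^{[J]}(t)\|\le C_JN^{-(J+1)/2}.
\]
\end{prop}

\item The main theorems are proved in Section 5. Section 6 contains three estimates on Weyl operators, and Section 7 contains a scattering criterion for \eqref{Hartree}.
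\end{enumerate}

\section{Global Smoothing Estimates for $\U_2(t)$}

\subsection{The free dynamics}

Let $\vartheta(\tau)=\min(|\tau|^{-3/4},|\tau|^{-3/2})$, which is integrable on $\R$.

\begin{lem}\label{dispersive}
On $L^2(\R^{3n})$, with $C$ independent of $n$ and of $z\in\R^3$, the three operators
\[
w_{12}^{1/2}e^{-i\tau H_0}w_{12}^{1/2},\qquad w_{13}^{1/2}e^{-i\tau H_0}w_{12}^{1/2},\qquad w(x_1-z)^{1/2}e^{-i\tau H_0}w_{12}^{1/2}
\]
have norm at most $C\vartheta(\tau)$.
\end{lem}

\begin{proof}
The dispersive estimate and H\"older's inequality give $\|fe^{i\tau\Delta}g\|\le C|\tau|^{-3/r}\|f\|_r\|g\|_r$ on $L^2(\R^3)$ for $r\ge2$. We use this with $r=2$ and $r=4$, and with translates of $w^{1/2}$. For the first operator, apply it in the variable $x_1-x_2$. In the other two, $e^{i\tau\Delta_2}$ commutes with the left factor, and each $e^{i\tau\Delta_j}$ with $j\ge3$ commutes with the right factor. These unitaries can be moved to the outside. It remains to apply the estimate in $x_1$, with the other variables fixed.
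\end{proof}

\begin{lem}\label{free}
Proposition \ref{U2 prop} holds with $G_2$ replaced by $H_0$, and with $\theta=0$.
\end{lem}

\begin{proof}
In the $n$-particle sector, $\A$ acts as $\sqrt{n(n-1)}\,w_{12}^{1/2}$. The vector $\A^\dag F_2$ is $\sqrt{n(n-1)}$ times an average of terms $w_{ij}^{1/2}f$ with $\|f\|=\|F_2^{(n-2)}\|$. Powers of $n$ are absorbed by the weights in $X$ and $Y$. It is therefore enough to prove, with $C$ independent of $n$,
\begin{align}
\|w_{12}^{1/2}e^{-itH_0}\psi\|_{L^2_tL^2}&\le C\|\psi\|,\label{Kato}\\
\Big\|w_{12}^{1/2}\int_0^tds\,e^{-i(t-s)H_0}w_{ij}^{1/2}f(s)\Big\|_{L^2_tL^2}&\le C\|f\|_{L^2_tL^2}.\label{retarded}
\end{align}
Indeed, \eqref{Kato} and Minkowski's inequality control $\Phi(0)$ and $F_1$. The dual of \eqref{Kato} gives the $L^\infty_t$ bound for the contribution of $F_2$. Applied on $[T,\infty)$, it also gives the convergence as $t\to\infty$.

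Lemma \ref{dispersive} and Young's inequality imply \eqref{retarded} when $\{i,j\}$ meets $\{1,2\}$. They also imply \eqref{Kato}, by the $TT^*$ argument. Now let $\{i,j\}=\{3,4\}$, $H'=-\Delta_1-\Delta_2$ and $H''=H_0-H'$. Then
\[
\big\langle f'(t),w_{12}^{1/2}e^{-i(t-s)H_0}w_{34}^{1/2}f(s)\big\rangle=\big\langle w_{34}^{1/2}e^{i(t-s)H''}f'(t),\,w_{12}^{1/2}e^{-i(t-s)H'}f(s)\big\rangle .
\]
Use the Schwarz inequality in $(t,s)$. Then apply \eqref{Kato}, in the variable $s$ for the first factor and in $t$ for the second. The double integral is at most $C\|f'\|_{L^2_tL^2}\|f\|_{L^2_tL^2}$, which proves \eqref{retarded}.
\end{proof}

\subsection{Removing the pair source}

Define the symmetric kernel
\begin{equation}
k_t=-i\int_0^tds\,e^{i(t-s)(\Delta_x+\Delta_y)}\big[V(x-y)\varphi_s(x)\varphi_s(y)\big],\qquad \kappa_t(x)=\|k_t(x,\cdot)\|_2 .
\end{equation}
The source has the form $w_{12}^{1/2}f(s)$ with $\|f(s)\|\le Cb(s)$. By the dual of \eqref{Kato}, $k_t$ is bounded in $L^2(\R^6)$, and $e^{-it(\Delta_x+\Delta_y)}k_t$ converges in $L^2(\R^6)$. By Lemma \ref{dispersive},
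\begin{equation}\label{g}
\|w_{12}^{1/2}k_t\|_2+\|w*\kappa_t^2\|_\infty^{1/2}\le Cg(t),\qquad g(t):=\int_0^tds\,\vartheta(t-s)b(s),
\end{equation}
and $g\in L^2(0,\infty)$. Let
\[
T_t=\exp\Big(\frac12\iint dxdy\,\big(k_t(x,y)a_x^\dag a_y^\dag-\mathrm{h.c.}\big)\Big).
\]
Since $\|k_t\|_2$ is bounded, the unitaries $T_t$ and $T_t^\dag$ are bounded on each $D(\N^m)$, uniformly in $t$; see, e.g., \cite{BOS}.

\begin{lem}\label{T lemma}
$T_t$ maps $X$ continuously into $X$, and $T_t^\dag$ maps $Y$ continuously into $Y$.
\end{lem}

\begin{proof}
We have $T^\dag a_xT=a_x+r_x$, where $r_x=\int dz\,(p(x,z)a_z+s(x,z)a_z^\dag)$ and
\[
p=\frac{k\bar k}{2!}+\frac{(k\bar k)^2}{4!}+\cdots,\qquad s=k+\frac{k\bar kk}{3!}+\cdots .
\]
Here products are compositions of integral operators. These series show that
\[
\|r_x\Phi\|\le C\kappa(x)\|(\N+1)^{1/2}\Phi\|,\qquad |s(x,y)-k(x,y)|\le C\kappa(x)\kappa(y).
\]
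Moreover,
\[
T^\dag a_xa_yT-a_xa_y=r_xa_y+r_ya_x+r_xr_y+s(x,y).
\]
Multiply by $w(x-y)^{1/2}$ and use \eqref{g}. We obtain
\[
\A T_t=T_t(\A+D_t),\qquad \|D_t\Phi\|\le Cg(t)\|(\N+1)\Phi\|.
\]
The operator $D_t$ changes the particle number by at most two. Hence $D_t$ and $D_t^\dag$ satisfy the corresponding bounds with any weight $(\N+1)^m$. Since $g\in L^2$, the first claim follows. The second follows from $T_t^\dag\A^\dag=(\A^\dag+D_t^\dag)T_t^\dag$, because the product of two $L^2_t$ functions is in $L^1_t$.
\end{proof}

\begin{lem}\label{conjugation}
There is a self-adjoint quadratic operator $R_2(t)$ such that, for all $m$,
\begin{equation}\label{R2}
\|(\N+1)^mR_2(t)(\N+1)^{-m-1}\|\le C_mb(t)^2 .
\end{equation}
The propagator $\U'$ of $H_0+R_2(t)$ is bounded on each $D(\N^m)$, uniformly in both times. For a real function $\theta$, we have $\U_2(t;0)=e^{i\theta(t)}T_t\,\U'(t;0)$.
\end{lem}

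\begin{proof}
We have $\U_2(t;0)W(f)\U_2(t;0)^\dag=W(\Theta_tf)$, where $\Theta_t$ is the real-linear flow of the linearized Hartree equation. Its generator is $i\Delta+L_1+L_2$, with
\[
L_1f=-i(V*|\varphi_t|^2)f-i\varphi_t\,V*(\overline{\varphi_t}f),\qquad L_2f=-i\varphi_t\,V*(\varphi_t\bar f).
\]
The operator norms satisfy $\|L_1\|+\|L_2\|\le3\|V\|_1b(t)^2$.

Likewise $T_tW(f)T_t^\dag=W(e^{K}f)$, where $Kf=\int dy\,k_t(\cdot,y)\overline{f(y)}$. By the definition of $k_t$, we have $\dot K=[i\Delta,K]+L_2$. After conjugation by $e^{it\Delta}$, all these operators are norm differentiable. We find that $e^{-K}\Theta_t$ has the generator $i\Delta+R$, where
\[
R=e^{-K}(L_1+L_2)e^{K}-\int_0^1d\tau\,e^{-\tau K}L_2e^{\tau K}.
\]
The terms $L_2$ cancel at order zero in $K$. Every other term of $R-L_1$ contains a Hilbert--Schmidt factor $K$. Hence $\|R-L_1\|_{HS}\le Cb(t)^2$.

Since $L_1$ is complex linear, the infinitesimal symplectic map $R$ corresponds to a quadratic Hamiltonian $R_2=\dG(h)+\iint(\ell\,a^\dag a^\dag+\mathrm{h.c.})$ with $\|h\|+\|\ell\|_2\le Cb(t)^2$. This gives \eqref{R2}, as well as
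\[
\pm i[R_2,(\N+1)^m]\le C_mb(t)^2(\N+1)^m .
\]
Gronwall's lemma and \eqref{b} give the bounds for $\U'$. Finally, $T_t^\dag\U_2(t;0)$ and $\U'(t;0)$ implement the same symplectic map. By irreducibility of the Weyl operators, they differ by a phase.
\end{proof}

\subsection{Proof of Proposition \ref{U2 prop}}

First suppose that $F_2$ vanishes near $x=y$, so that $F$ is locally integrable with values in each $D(\N^m)$. By Lemma \ref{conjugation}, $\Phi'=e^{-i\theta}T_t^\dag\Phi$ solves
\[
i\partial_t\Phi'=(H_0+R_2)\Phi'+F',\qquad F'=e^{-i\theta}T_t^\dag F.
\]
By Lemma \ref{T lemma}, $F'\in Y$. Let $\Phi''\in X$ be the solution of the free equation with the same initial value and the same source, given by Lemma \ref{free}. Then
\[
\Phi'(t)-\Phi''(t)=-i\int_0^tds\,\U'(t;s)R_2(s)\Phi''(s).
\]
By \eqref{R2} and \eqref{b}, all moments of $\Phi'$ are bounded in time. Hence $R_2\Phi'\in Y$. A second use of Lemma \ref{free}, with the source $F'+R_2\Phi'$, shows that $\Phi'\in X$ and that $e^{itH_0}\Phi'(t)$ converges.

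By Lemma \ref{T lemma}, $\Phi\in X$. The convergence statement follows because $e^{itH_0}T_te^{-itH_0}$ converges strongly, its kernel being convergent in $L^2(\R^6)$. All the bounds involve only seminorms of $F$ in $Y$. They extend to general $F$ on replacing $F_2$ by $\one(|x-y|>\varepsilon)F_2$ and letting $\varepsilon\to0$. \qed

\medskip

We record a consequence. Let $\Phi$ and $\widetilde\Phi$ solve the equation of Proposition \ref{U2 prop} on $[s,t]$, with sources $F$ and $\widetilde F$. Then
\begin{equation}\label{bilinear}
\langle\Phi,\widetilde\Phi\rangle\Big|_s^t=i\int_s^td\tau\,\big(\langle F,\widetilde\Phi\rangle-\langle\Phi,\widetilde F\rangle\big).
\end{equation}
This is the product rule when the sources take values in $\F$. The general case follows by the approximation just used.

\section{A Morawetz Estimate for the Full Dynamics}

In this section $p=|\chi_t\rangle\langle\chi_t|$ and $q=1-p$, and a subscript indicates the particle on which they act. We put $\Xi_t=\Pi_t\Psi_t$.

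\subsection{The projected equation}

In the sectors $n\le2N$ we have $\pm\V\le\frac12H_0+Cn$. The vector $\Psi^{(n)}_0$ is a multiple of $\varphi^{\otimes n}$. Conservation of energy therefore gives
\begin{equation}\label{energy}
\|\nabla_1\Psi^{(n)}_t\|\le C\|\Psi_0^{(n)}\|\qquad(1\le n\le2N,\ t\in\R).
\end{equation}

\begin{lem}\label{projected}
We have $i\partial_t\Xi_t=\h\Xi_t+F_t$, where $F_t$ lies in the range of $\one(\M_t>cN-2)\one(\N\le2N)$. Moreover,
\[
\|F_t^{(n)}\|\le CN\|\chi_t\|_\infty\|\Psi_0^{(n)}\|,\qquad \|\nabla_1\Xi_t^{(n)}\|\le C\|\Psi_0^{(n)}\| .
\]
\end{lem}

\begin{proof}
Since $\Pi_t=e^{-itH_0}\Pi_0e^{itH_0}$, the equation holds with $F_t=[\Pi_t,\V]\Psi_t$. The operator $\V$ commutes with $\N$ and changes $\M_t$ by at most two. This gives the statement on the range.

In a sector $2\le n\le2N$, write
\[
\Pi_t=p_1p_2\Pi^0+(p_1q_2+q_1p_2)\Pi^1+q_1q_2\Pi^2,\qquad \Pi^l=\one\Big(l+\sum_{j\ge3}q_j\le cN\Big).
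\]
The $\Pi^l$ commute with $V_{12}$ and with $\nabla_1$. The bound on $\nabla_1\Xi$ follows from \eqref{energy} and $\|\nabla p\|=\|\nabla\chi\|_2$, and the case $n=1$ is the same. Furthermore, $\Pi_t-\Pi^2=(1-q_1q_2)(\Pi_t-\Pi^2)$. Therefore
\[
\|[\Pi_t,V_{12}]\|\le2\|V_{12}(1-q_1q_2)\|\le4\|V\|_2\|\chi_t\|_\infty .
\]
Summing over pairs proves the bound on $F_t$.
\end{proof}

\subsection{Proof of Proposition \ref{Morawetz prop}}

For $\mu_R(x)=(R^2+|x|^2)^{1/2}$ on $\R^3$, we have $R^2\mu_R^{-3}\le\nabla^2\mu_R\le\mu_R^{-1}$ and $-\Delta^2\mu_R=15R^4\mu_R^{-7}$. Put
\[
\mu=\sum_{l\ge0}2^{-\sigma l}(\mu_{2^l}-2^l).
\]
Keeping a term with $2^l\sim\langle x\rangle$ for the lower bounds, we get
\begin{equation}\label{mu}
|\nabla\mu|\le C\min(1,|x|),\qquad C^{-1}\langle x\rangle^{-1-\sigma}\le\nabla^2\mu\le C\langle x\rangle^{-1},\qquad -\Delta^2\mu\ge C^{-1}\langle x\rangle^{-3-\sigma}.
\end{equation}

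Fix a sector $2\le n\le2N$, and omit the superscript $(n)$. On $\R^{3n}$, let
\[
M=\sum_{i<j}\mu(x_i-x_j),\qquad Z=i[H_0,M]=-i(2\nabla M\cdot\nabla+\Delta M).
\]
By \eqref{mu} and Lemma \ref{projected}, $\|Z\Xi\|\le CN^2\|\Psi_0\|$. The virial identity reads
\begin{align}
\frac d{dt}\langle\Xi,Z\Xi\rangle&=\binom n2\Big(4\big\langle(\nabla_1-\nabla_2)\Xi,\nabla^2\mu(x_1-x_2)(\nabla_1-\nabla_2)\Xi\big\rangle-4\big\langle\Xi,\Delta^2\mu(x_1-x_2)\Xi\big\rangle\Big)\notag\\
&\quad-\frac2N\binom n2\Big\langle\Xi,\Big(B_0+\sum_{j\ge3}B_j\Big)\Xi\Big\rangle+2\operatorname{Im}\langle Z\Xi,F\rangle,\label{virial}
\end{align}
where
\[
B_0=2\nabla V(x_1-x_2)\cdot\nabla\mu(x_1-x_2),\qquad B_j=\nabla V(x_1-x_2)\cdot\big(\nabla\mu(x_1-x_j)-\nabla\mu(x_2-x_j)\big).
\]
By \eqref{assumption} and \eqref{mu}, $|B_0|+|B_j|\le Cw_{12}$. Thus every term in \eqref{virial} is continuous for $\Xi\in H^1$ and $F\in L^2$. The integrated identity is justified by applying $(1+\varepsilon(\h+Cn))^{-1}$ to the equation and letting $\varepsilon\to0$.

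Let $I=\langle\Xi,w_{12}\Xi\rangle$. By \eqref{mu} and the local Hardy inequality in the variable $x_1-x_2$, the first line of \eqref{virial} is at least $c_1\binom n2I$. Here $c_1>0$ depends only on $\sigma$.

To estimate $B_j$, insert $1=p_j+q_j$. Since $\|\chi_t\|_\infty\le C_\chi t^{-3/2}$, we have $\|\langle x\rangle^{-1}*|\chi_t|^2\|_\infty\le C_\chi/t$. The mean value theorem and \eqref{mu} then give
\[
|\langle p_j\Xi,B_jp_j\Xi\rangle|\le\frac{C_\chi}t\,I .
\]
The projections $p_j,q_j$ commute with $w_{12}$. The remaining terms of $\langle\Xi,B_j\Xi\rangle$ are therefore bounded by $CI^{1/2}\|q_jw_{12}^{1/2}\Xi\|$. Now $\Xi$ lies in the spectral subspace $\sum_{j\ge3}q_j\le cN$, and so does $w_{12}^{1/2}\Xi$. Consequently,
\[
\sum_{j\ge3}\|q_jw_{12}^{1/2}\Xi\|\le\sqrt n\,\Big(\sum_{j\ge3}\|q_jw_{12}^{1/2}\Xi\|^2\Big)^{1/2}\le\sqrt{2c}\,N\,I^{1/2}.
\]
Altogether, with $C_1$ depending only on $V$,
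\[
\frac d{dt}\langle\Xi,Z\Xi\rangle\ge\binom n2\Big(c_1-C_1\sqrt c-\frac{C_1}N-\frac{C_\chi}t\Big)I-CN^3\|\chi_t\|_\infty\|\Psi_0\|^2 .
\]
Choose $c$ so that $C_1\sqrt c\le c_1/4$. For large $N$ and $t\ge T_0$, with $T_0$ large, the bracket is at least $c_1/2$. Integrate in time, using the bound on $Z\Xi$ and the integrability of $\|\chi_t\|_\infty$. Since $\|\A\Xi^{(n)}\|^2=n(n-1)I$, summing over $n$ proves the proposition. \qed

\section{Difference between the Full Dynamics and Its Expansion}

In this section we prove Proposition \ref{comparison prop}. By Lemma \ref{criterion}, \eqref{b} holds.

\subsection{The approximate solution}

By \eqref{factorization}, $G_3$ and $G_4$ map $X$ into $Y$. Proposition \ref{U2 prop} and induction show that the solutions of \eqref{Phi j} exist and belong to $X$. Moreover,
\begin{equation}\label{residual}
i\partial_t\Phi^{[J]}=G\Phi^{[J]}-\rho,\qquad \rho=N^{-(J+1)/2}\big(G_3\Phi_J+G_4\Phi_{J-1}+N^{-1/2}G_4\Phi_J\big).
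\end{equation}
Write $\rho=\rho_1+\A^\dag\rho_2$. Then
\begin{equation}\label{rho}
\|\rho_1\|_{L^1_t}+\|\rho_2\|_{L^2_t}\le C_JN^{-(J+1)/2}.
\end{equation}
When we apply \eqref{bilinear}, the contributions of $G_3$ and $G_4$ cancel, because the forms in \eqref{factorization} are symmetric. Taking both vectors equal to $\Phi^{[J]}$, we obtain
\begin{equation}\label{norm}
\sup_t\big|\,\|\Phi^{[J]}(t)\|^2-1\big|\le C_JN^{-(J+1)/2}.
\end{equation}

\subsection{Proof of Proposition \ref{comparison prop}}

We may assume that $N$ is large. Let $c$ be the constant of Proposition \ref{Morawetz prop}, and let $\delta=\sqrt{c/8}$. Choose a normalized Schwartz function $\chi$ with $\|\chi-\varphi_+\|_2\le\delta/2$. Increasing $T_0$ if necessary, we have $\|\varphi_t-\chi_t\|_2\le\delta$ for $t\ge T_0$. None of these choices depends on $N$.

Put $\Psi^{[J]}_t=W_t\Phi^{[J]}(t)$. All moments of $\Phi^{[J]}$ are bounded, so Lemma \ref{tail} gives
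\begin{equation}\label{tails}
\sup_{t\ge0}\|\one(\N>2N)\Psi_t^{[J]}\|+\sup_{t\ge T_0}\|\one(\M_t>cN-2)\Psi_t^{[J]}\|=O(N^{-\infty}).
\end{equation}
Define
\[
\Xi_t=\one(\N\le2N)\Psi_t\quad\text{for }t<T_0,\qquad \Xi_t=\Pi_t\Psi_t\quad\text{for }t\ge T_0 .
\]
On each of the two intervals, $i\partial_t\Xi=\h\Xi+F$. Here $F=0$ on the first interval, and $F$ is given by Lemma \ref{projected} on the second. By \eqref{tails},
\begin{equation}\label{replace}
\langle\Psi_t,\Psi_t^{[J]}\rangle=\langle\Xi_t,\Psi_t^{[J]}\rangle+O(N^{-\infty}).
\end{equation}

By \eqref{Hepp}, \eqref{residual} and \eqref{bilinear}, the variation of $\langle\Xi_t,\Psi_t^{[J]}\rangle$ on each of the two intervals is bounded by
\begin{equation}\label{variation}
\int_0^\infty dt\,\Big(|\langle F_t,\Psi^{[J]}_t\rangle|+\|\rho_1(t)\|+\|\A W_t^\dag\Xi_t\|\,\|\rho_2(t)\|\Big).
\end{equation}
The first term contributes $O(N^{-\infty})$. This follows from Lemma \ref{projected}, \eqref{tails} and the integrability of $\|\chi_t\|_\infty$.

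For the last term, note that $W_ta_xW_t^\dag=a_x-\sqrt N\varphi_t(x)$ and that $\Xi_t$ has at most $2N$ particles. Hence
\[
\|\A W_t^\dag\Xi_t\|\le\|\A\Xi_t\|+CNb(t).
\]
For $t<T_0$ we have $\|\A\Xi_t\|\le CN$, by \eqref{energy} and Hardy's inequality. For $t\ge T_0$ we use Proposition \ref{Morawetz prop}. It follows that $\|\A W_t^\dag\Xi_t\|_{L^2_t}\le CN^{3/2}$. By \eqref{rho}, the expression \eqref{variation} is at most $C_JN^{1-J/2}$.

Since $\langle\Psi_0,\Psi_0^{[J]}\rangle=1$, this bound, \eqref{replace} and \eqref{norm} yield
\[
\sup_{t\ge0}\|\Psi_t-\Psi_t^{[J]}\|^2\le C_JN^{1-J/2}.
\]
Apply this with $2J+4$ in place of $J$. The difference $\Phi^{[2J+4]}-\Phi^{[J]}$ has norm $O(N^{-(J+1)/2})$ uniformly in time, so the proposition follows. \qed

\section{Proof of Main Theorems}

\subsection{Proof of Theorem \ref{expansion}}

The bounds on $\Phi_j$ are contained in Proposition \ref{comparison prop}. The operator $\N_+$ commutes with $\Lambda_t$. It satisfies $\N_+\le\N$, and so $\N_+\le N$ on the range of $P_N$. For $J'>J$, \eqref{coherent} and Lemma \ref{projection} bound the norm in \eqref{expansion bound} by
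\[
(N+1)^md_N\|\Psi_t-W_t\Phi^{[J']}(t)\|+C\sum_{j=J+1}^{J'}N^{-j/2}\|(\N+1)^{m+1}\Phi_j(t)\| .
\]
Choose $J'=J+2m+1$ and apply Proposition \ref{comparison prop}. \qed

\subsection{Proof of Theorem \ref{main}(a)}

Write $\psi=\psi_{N,t}=\psi^{\rm e}+\psi^{\rm o}$, according to the parity of $\N_+$. Theorem \ref{expansion} with $J=0$ and Lemma \ref{projection} give
\begin{equation}\label{moments}
\|(\N_++1)\psi\|\le C .
\end{equation}
The vector $\Phi_0(t)$ contains only even particle numbers. Its component with odd $\N_+$ therefore has an odd number of particles in the mode $\varphi_t$. We apply Lemma \ref{odd} to $(\N_++1)$ times this component. Together with Theorem \ref{expansion}, this gives
\begin{equation}\label{odd part}
\|(\N_++1)\psi^{\rm o}\|\le CN^{-1/2}.
\end{equation}
Both bounds are uniform in $t$.

Now let $p=|\varphi_t\rangle\langle\varphi_t|$ and $q=1-p$. For a symmetric $N$-particle vector $\zeta$,
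\[
\|q_1\zeta\|=N^{-1/2}\|\N_+^{1/2}\zeta\|,\qquad \|q_1q_2\zeta\|\le CN^{-1}\|\N_+\zeta\| .
\]
Let $O$ act on the first $k$ particles, with $\|O\|\le1$. In $\langle\psi,O\psi\rangle$, insert $\prod_{j\le k}(p_j+q_j)$ on both sides of $O$ and expand.

The term with no $q$ equals $\langle\varphi_t^{\otimes k},O\varphi_t^{\otimes k}\rangle\|p_1\cdots p_k\psi\|^2$. By \eqref{moments}, it differs from $\langle\varphi_t^{\otimes k},O\varphi_t^{\otimes k}\rangle$ by at most $Ck/N$.

A term with at least two factors $q$ is bounded by $\|q_1\psi\|^2$ or by $\|q_1q_2\psi\|$, and hence by $C/N$.

A term with exactly one $q$ changes $\N_+$ by one. It only couples $\psi^{\rm e}$ with $\psi^{\rm o}$. By \eqref{moments} and \eqref{odd part}, it is bounded by
\[
\|\psi^{\rm o}\|\,\|q_1\psi^{\rm e}\|+\|\psi^{\rm e}\|\,\|q_1\psi^{\rm o}\|\le C/N .
\]
Taking the supremum over $O$ proves \eqref{uniform}. \qed

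\subsection{Proof of Theorem \ref{S matrix}}

Now $b\in L^2(\R)$, by Lemma \ref{criterion} and time reversal. We repeat the preceding proofs with the factorized datum $\varphi_s^{\otimes N}$ at an initial time $s<0$. All constants are independent of $s$. Indeed, Section 2 uses only $\|b\|_{L^2}$, and \eqref{energy} uses only the $H^1$ bound. In Section 4 there may be a third interval $[s,-T_0]$. On it we use the projection built from a Schwartz approximation of $\varphi_-$, and Section 3 applies with $|t|$ in place of $t$.

Put $\psi^s=e^{isH_N}\varphi_s^{\otimes N}$, and fix $J\ge1$. By the last statement of Proposition \ref{U2 prop} and the strong continuity of the Weyl operators, $e^{itH_0}\Lambda_t\Phi^{[2J]}(t)$ converges up to a phase as $t\to\infty$. Choose times $t_n\to\infty$ along which the phase converges too, and call the limit $\zeta$. By Theorem \ref{expansion},
\begin{equation}\label{zeta}
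\limsup_{n\to\infty}\|e^{it_nH_0}e^{-it_nH_N}\psi^s-\zeta\|\le C_JN^{-J}.
\end{equation}
It follows that $\|\psi^s-\Omega_N^+\zeta\|\le C_JN^{-J}$. Since $\Omega_N^+$ is an isometry, also $\|(\Omega_N^+)^\dag\psi^s-\zeta\|\le C_JN^{-J}$.

By \eqref{zeta}, $|\,\|\zeta\|-1|\le C_JN^{-J}$. By \eqref{zeta} and \eqref{uniform}, the $k$-particle marginal of $\zeta$ is within $C_k/N$ of $|\varphi_+\rangle\langle\varphi_+|^{\otimes k}$. The same two statements therefore hold for $(\Omega_N^+)^\dag\psi^s$. Finally, $\psi^s\to\Omega_N^-\varphi_-^{\otimes N}$ as $s\to-\infty$. \qed

\subsection{Proof of Theorem \ref{main}(b)}

Let $\eta,L,T_1$ be as in Lemma \ref{criterion}. Since $\varphi_t$ does not scatter, every interval $[T-L,T]$ with $T\ge T_1$ contains a time $t$ with $\|\varphi_t\|_4>\eta$. Summing the Gagliardo--Nirenberg inequality over the cubes $B$ of a unit grid gives
\[
\|u\|_4^4\le C\|u\|_{H^1}^3\sup_B\|u\|_{L^2(B)} .
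\]
So there is $c_0>0$ such that, at each of these times, some unit cube $B$ satisfies
\begin{equation}\label{concentration}
\int_B dx\,|\varphi_t|^2\ge2c_0 .
\end{equation}

We show that the $N$-body density cannot concentrate in this way. Let $y=N^{-1}\sum_jx_j$ and $r=(x_j-y)_{j\le N}$. Normalize $dr$ so that Lebesgue measure on $\R^{3N}$ is $dy\,dr$. Then
\[
H_N=-N^{-1}\Delta_y+H_{\rm rel},
\]
where $H_{\rm rel}$ acts only on $r$. For fixed $r$, the condition $x_1\in B$ confines $y$ to a unit cube. The dispersive estimate in $y$, followed by Minkowski's inequality, gives
\begin{align*}
\|\one_B(x_1)e^{-itH_N}\zeta\|&\le\|e^{-itH_N}\zeta\|_{L^2_rL^\infty_y}\le C(N/t)^{3/2}\|e^{-itH_{\rm rel}}\zeta\|_{L^2_rL^1_y}\\
&\le C(N/t)^{3/2}\|\zeta\|_{L^1_yL^2_r}.
\end{align*}
Take $\zeta=\one(|y-y_0|\le R)\varphi^{\otimes N}$, for which $\|\zeta\|_{L^1_yL^2_r}\le CR^{3/2}$. Uniformly in $B$, we obtain
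\begin{equation}\label{spreading}
\big(\Tr\one_B\gamma^{(1)}_{N,t}\big)^{1/2}\le C\Big(\frac{NR}t\Big)^{3/2}+\|\one(|y-y_0|>R)\varphi^{\otimes N}\| .
\end{equation}

For fixed $N$, let first $t\to\infty$ and then $R\to\infty$. This shows that $\sup_B\Tr\one_B\gamma^{(1)}_{N,t}\to0$. Together with \eqref{concentration}, it proves the first claim.

If $|x|\varphi\in L^2$, take $y_0=\int x|\varphi|^2$ and $R=\lambda/\sqrt N$. By Chebyshev's inequality, the right side of \eqref{spreading} is at most $C(\lambda\sqrt N/t)^{3/2}+C/\lambda$. Choose $\lambda$ large, and then $\lambda'$ large. We get $\Tr\one_B\gamma_{N,t}^{(1)}\le c_0$ for all $B$ and all $t\ge\lambda'\sqrt N$. Now use \eqref{concentration} with $T=T_1+L+\lambda'\sqrt N$. This proves \eqref{failure}. \qed

\subsection{Proof of Theorem \ref{ground}}

Let $U=V*Q^2$ and $h_Q=-\Delta+U$. The function $U$ is bounded and Lipschitz, and it vanishes at infinity. We have $h_QQ=eQ$ with $e=2\E(Q)-\|\nabla Q\|_2^2<0$. Since $Q\ge0$, it is the ground state of $h_Q$. The eigenvalue $e$ is simple and isolated, and $Q$ decays exponentially. The solution $e^{-iet}Q$ does not scatter, so \eqref{failure} holds.

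We write $\langle\cdot\rangle_t$ for the expectation in $\psi_{N,t}$. By assumption and conservation of energy, $\langle H_N-E_N\rangle_t\le C$. Let $F$ be a real, symmetric, bounded Lipschitz function on $\R^{3N}$. For every $\tau\in\R$,
\[
0\le\big\langle e^{-i\tau F}(H_N-E_N)e^{i\tau F}\big\rangle_t=\langle H_N-E_N\rangle_t+\tau\frac d{dt}\langle F\rangle_t+\tau^2\langle|\nabla F|^2\rangle_t .
\]
Hence $|\frac d{dt}\langle F\rangle_t|\le C\|\nabla F\|_\infty$.

Take $F=N^{-2}\sum_{i\ne j}f(x_i,x_j)$, with $f$ real, bounded and Lipschitz. Then $\|\nabla F\|_\infty\le C_fN^{-1/2}$, and so
\[
\langle f(x_1,x_2)\rangle_t=\langle f(x_1,x_2)\rangle_0+o(1)\qquad\text{uniformly for }t\le T_N .
\]
This applies to $f=U(x_1)$. It extends to $f=V_{12}$ by approximating $V$ in $L^{3/2}$ and using \eqref{energy} with the Sobolev inequality. Conservation of energy now shows that $\langle-\Delta_1\rangle_t=\|\nabla Q\|_2^2+o(1)$. Thus $\Tr h_Q\gamma^{(1)}_{N,t}=e+o(1)$. The spectral gap of $h_Q$ gives $\langle Q,\gamma^{(1)}_{N,t}Q\rangle\to1$ uniformly for $t\le T_N$, which implies the convergence in trace norm. \qed

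\section{Estimates on Weyl Operators}

The first lemma compensates for the factor $d_N$. It plays the role of Lemma 6.3 of \cite{CL}.

\begin{lem}\label{projection}
For every $\Phi\in D(\N)$, we have $\|\Lambda_t\Phi\|\le C\|(\N+1)\Phi\|$.
\end{lem}

\begin{proof}
For $f\ne0$, let $a=a(f/\|f\|_2)$. Then $[a,[a,W(f)]]=\|f\|_2^2\,W(f)$. Expanding the commutators gives
\[
|\langle\Phi,W(f)\Phi'\rangle|\le\frac{C}{1+\|f\|_2^2}\|(\N+1)\Phi\|\,\|(\N+1)\Phi'\| .
\]
Up to a phase, $W_t^\dag e^{i\tau\N}W_t$ equals $W(\sqrt N(e^{i\tau}-1)\varphi_t)e^{i\tau\N}$. Since $P_N=\frac1{2\pi}\int_{-\pi}^\pi d\tau\,e^{i\tau(\N-N)}$, we get
\[
\|P_NW_t\Phi\|^2\le C\|(\N+1)\Phi\|^2\int_{-\pi}^\pi\frac{d\tau}{1+N|e^{i\tau}-1|^2}\le\frac C{\sqrt N}\|(\N+1)\Phi\|^2 .
\]
The lemma follows from $d_N^2\le C\sqrt N$.
\end{proof}

\begin{lem}\label{odd}
There is an absolute constant $m_0$ with the following property. If $\Phi$ has an odd number of particles in the mode $\varphi_t$, then $\|\Lambda_t\Phi\|\le CN^{-1/2}\|(\N+1)^{m_0}\Phi\|$.
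\end{lem}

\begin{proof}
Identify $\F$ with $L^2(\R)\otimes\F_\perp$, where $\F_\perp$ is the Fock space over $\{\varphi_t\}^\perp$. We do this so that $\xi=a(\varphi_t)+a^\dag(\varphi_t)$ is multiplication by the real variable. Then $\Phi$ is an odd function of $\xi$.

Division by $\xi$ maps odd Schwartz functions continuously to Schwartz functions. The Schwartz topology is generated by the powers of the number operator of this mode, and the division commutes with $\N_+$. Hence $\Phi=\xi\Phi'$, with $\|(\N+1)^2\Phi'\|\le C\|(\N+1)^{m_0}\Phi\|$.

Since $W_t^\dag(\N-N)W_t=\N+\sqrt N\xi$, we have $\Lambda_t(\N+\sqrt N\xi)=0$. Thus $\Lambda_t\Phi=-N^{-1/2}\Lambda_t\N\Phi'$, and Lemma \ref{projection} applies.
\end{proof}

\begin{lem}\label{tail}
Let $\alpha>0$, and let $q$ be an orthogonal projection on $L^2(\R^3)$ with $\|q\varphi_t\|_2^2\le\alpha$. For every $m$ and all $N\ge N_0(\alpha)$,
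\[
\|\one(\dG(q)>2\alpha N)W_t\Phi\|\le C_mN^{-m/2}\|(\N+1)^m\Phi\| .
\]
\end{lem}

\begin{proof}
Let $f=\sqrt Nq\varphi_t$. The operator
\[
D=W_t^\dag\dG(q)W_t=\dG(q)+a^\dag(f)+a(f)+\|f\|_2^2
\]
maps the subspace $\N\le n$ into the subspace $\N\le n+1$, with norm at most $(\sqrt{n+1}+\sqrt{\alpha N})^2$. Take $n=\lfloor\sqrt N\rfloor$. For large $N$, it follows that $\|D^n\one(\N\le n)\|\le(3\alpha N/2)^n$. Therefore
\[
\|\one(D>2\alpha N)\one(\N\le n)\|\le(3/4)^n .
\]
On the other hand, $\|\one(\N>n)\Phi\|\le N^{-m/2}\|(\N+1)^m\Phi\|$.
\end{proof}

In \eqref{tails}, this lemma is used with $q=1$, $\alpha=1$, and with $q=1-|\chi_t\rangle\langle\chi_t|$, $\alpha=c/8$.

\section{A Scattering Criterion for the Hartree Equation}

The following lemma adapts the argument of Tao \cite{T} and of Dodson and Murphy \cite{DM} to \eqref{Hartree}. We use the Strichartz estimates of \cite{KT}, including the endpoint.

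\begin{lem}\label{criterion}
There are $\eta,L,T_1>0$, depending on $V$ and $\varphi$, such that the following are equivalent.
\begin{enumerate}
\item[(i)] $\varphi_t$ scatters.
\item[(ii)] $\|\varphi_t\|_4\le\eta$ on some interval $[T-L,T]$ with $T\ge T_1$.
\item[(iii)] $\varphi_t\in L^2([0,\infty);W^{1,6})$, and $e^{-it\Delta}\varphi_t$ converges in $H^1$.
\end{enumerate}
In particular, (i) implies \eqref{b}.
\end{lem}

\begin{proof}
Clearly (iii) implies (i), and it implies \eqref{b} since $W^{1,6}\subset L^\infty$. If (i) holds, then $\varphi_+\in H^1$ and $\|e^{it\Delta}\varphi_+\|_4\to0$. Interpolating with the $H^1$ bound, we get $\|\varphi_t\|_4\to0$, which gives (ii).

Assume (ii), and let $f_t=(V*|\varphi_t|^2)\varphi_t$. The inequalities of H\"older, Young and Hardy give
\begin{equation}\label{nonlinear}
\|f_t\|_1+\|f_t\|_{H^1}\le C,\qquad \|f_t\|_2\le C\|\varphi_t\|_4^2,\qquad \|f_t\|_{W^{1,6/5}}\le C\|\varphi_t\|_6^2 .
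\end{equation}
For $t\ge T$, write
\[
e^{i(t-T)\Delta}\varphi_T=e^{it\Delta}\varphi-i\int_0^{T-L}ds\,e^{i(t-s)\Delta}f_s-i\int_{T-L}^Tds\,e^{i(t-s)\Delta}f_s=:u_0+u_1+u_2 .
\]
We estimate the three terms in $L^4([T,\infty);L^6)$, using $\|e^{it\Delta}u\|_{L^4_tL^6}\le C\|u\|_{H^{1/2}}$.

The norm of $u_0$ tends to zero as $T\to\infty$. By \eqref{nonlinear}, $\|f_s\|_{H^{1/2}}\le C\eta$ on $[T-L,T]$, so the norm of $u_2$ is at most $CL\eta$. The function $u_1$ is the free evolution of $e^{-i(T-L)\Delta}\varphi_{T-L}-\varphi$, and so $\|u_1\|_{L^4_tL^3}\le C$. The dispersive estimate gives $\|u_1(t)\|_\infty\le C(t-T+L)^{-1/2}$. By interpolation, the norm of $u_1$ is at most $CL^{-1/8}$.

Given $\varepsilon>0$, we can thus choose $L$, then $\eta$, and then $T_1\ge L$, so that the sum has norm at most $\varepsilon$. Let $z(T')=\|\varphi_t\|_{L^4([T,T'];L^6)}$. The Strichartz estimate with source in $L^2_tW^{1,6/5}$ and \eqref{nonlinear} give
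\[
z(T')\le\varepsilon+Cz(T')^2 .
\]
For small $\varepsilon$, continuity yields $z(\infty)\le2\varepsilon$. Hence $f\in L^2([0,\infty);W^{1,6/5})$, and (iii) follows from the Strichartz estimates.
\end{proof}

\end{document}
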